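\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{ateo}{Theorem}
\renewcommand{\theateo}{\Alph{ateo}}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{deft}[lema]{Definition}
\newtheorem{cor}[lema]{Corollary}

\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\Int{int}
\DeclareMathOperator\size{size}
\DeclareMathOperator\dft{def}
\DeclareMathOperator\err{err}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\s}{\mathbb{S}^1}
\newcommand{\B}{\mathcal{B}}
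\newcommand{\Bb}{\overline{\mathcal{B}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Matings between compositions of Blaschke products and Kleinian groups on the Bers boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two Blaschke products $f,g$ of degree $k-1$ fixing the origin, and any group $G$ in the closure of a Bers slice of the $k$-punctured sphere, we construct an algebraic correspondence that mates the compositions of $f$ and $g$ with $G$. The group may be totally degenerate. We show that these correspondences are exactly the limits of the matings with quasi-Fuchsian groups. The time-reversible case answers three questions of Luo, Mj and Mukherjee: the correspondences on their Bers boundaries are matings with Bers boundary groups and have locally connected limit sets, they are classified by end invariants, and their limit sets carry no invariant line fields. The main tool is a distortion estimate, uniform over Teichm\"uller space, for a surgery that is not quasiconformal.
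\end{abstract}

\section{Introduction}

Bers compactified Teichm\"uller space by fixing one side of a quasi-Fuchsian group and letting the other side degenerate \cite{bers,maskit}. For most of the limiting groups the second side disappears, and the limit set becomes a dendrite. These groups are now well understood. They are classified by their end invariants \cite{minsky,bcm}, their limit sets are locally connected \cite{mj1,mj2}, and these sets carry no invariant line fields \cite{sullivan}.

The fixed side can also be occupied by a polynomial. Mj and Mukherjee \cite{mm2} mated punctured sphere groups with a polynomial $P$ by means of algebraic correspondences, and so obtained a Bers slice $\mathfrak B(P)$ of correspondences. Luo, Mj and Mukherjee \cite{lmm1} proved that it is precompact, and asked whether the three theorems above hold on its boundary. The difficulty is that a correspondence has no associated hyperbolic $3$-manifold. One cannot borrow the manifold of a Kleinian group by quasiconformal surgery, because parabolic points of the group are glued to repelling points of $P$.

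In this paper we show that all three theorems hold. We cut a round disk out of the Kleinian sphere at every cusp, and zip each hole shut. This turns the parabolic dynamics on the fixed side into expanding dynamics. Although the operation has infinite dilatation near every point of the limit set, we prove that its effects do not accumulate from one scale to the next.

\subsection{Statement of results}

Fix $k\ge4$, and Blaschke products $f,g$ of degree $k-1$ fixing $0$. Let $\Sigma$ be the double of the regular ideal $k$-gon, and $\B$ the Bers slice with fixed side $\Sigma$. For $G\in\Bb$, let $K_G$ be the complement of the invariant component covering $\Sigma$. The deleted covering correspondence of a rational map $R$ is
\[ \Cov_0^R:\quad x\mapsto x' \iff \frac{R(x)-R(x')}{x-x'}=0 .\]

\begin{ateo}\label{A}
For every $G\in\Bb$ there are rational maps $R_0,R_1$ of degree $k$ such that $F=\Cov_0^{R_1}\circ\Cov_0^{R_0}$ is a mating between the pair $(f,g)$ and $G$.
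\end{ateo}

Matings are defined in Definition~\ref{def.mating}. Up to finitely many identifications, the sphere consists of two disks and $k$ copies of $K_G$. On the disks, branches of $F$ and $F^{-1}$ act as $f\circ g$ and $g\circ f$. On the copies of $K_G$, the branches act as generators of $G$.

For $G\in\B$ the mating is unique. We write $\B(f,g)$ for the set of these matings. All matings are marked by their conjugacies with the maps.

\begin{ateo}\label{B}
The matings $F_G$ of Theorem~\ref{A} can be chosen so that $G\mapsto F_G$ is a bijection from $\Bb$ onto the closure of $\B(f,g)$. The limit set of each $F_G$ is locally connected and carries no invariant line field. The bijection is continuous on $\B$, and at every $G$ for which $\Int K_G/G$ is empty or is a union of thrice-punctured spheres.
\end{ateo}

The slices of \cite{mm2,lmm1} arise when $k=2d$, $f=g$, and the group has an extra symmetry.

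\begin{ateo}\label{C}
Let $d\ge3$, and let $P$ lie in the principal hyperbolic component of polynomials of degree $2d-1$.
\begin{enumerate}[(i)]
\item Every correspondence in $\partial\mathfrak B(P)$ is a mating of $P$ with a unique group on the Bers boundary of the $(d+1)$-punctured sphere.
\item Every such group occurs exactly once. Thus $\partial\mathfrak B(P)$ is classified by end invariants.
\item The limit sets of these correspondences are locally connected and carry no invariant line fields.
\end{enumerate}
\end{ateo}

This answers parts (2), (3) and (4) of \cite[Question 1.2]{lmm1}, and part (2) of \cite[Question 7.3]{mm2}.

\begin{cor}\label{cor}
For $d=3$, the closure of $\mathfrak B(P)$ is a closed disk.
\end{cor}

\subsection{Background and prior constructions}

Matings of maps with groups were discovered by Bullett and Penrose \cite{bp}. Quasiconformal constructions for parabolic maps are given in \cite{bl,bllm}, and a construction by pinching in \cite{bh}. Hyperbolic maps are mated with cusped Fuchsian groups by David surgery \cite{lmmn,mm1,mm2}.

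Less is known for boundary groups. Finitely many quasiconformal classes of cusped boundary groups are mated in \cite[\S7]{mm1}, and a treatment of all geometrically finite ones is announced in \cite{lmm1}. The latter paper also proves that for $d=3$ the closures of the slices $\mathfrak B(P)$ are homeomorphic to one another.

The closest result is the recent \cite[Theorem D]{lmm3}, which contains the first matings of polynomials with degenerate groups. It concerns Bers boundaries of \emph{cocompact} lattices. There the surgery is quasiconformal, the correspondences are not algebraic, and it is left open whether the matings exhaust the boundary. As far as we know, Theorem~\ref{A} gives the first algebraic matings with degenerate groups.

\subsection{Relation to other work}

We take the setting of a pair of maps from Bullett, Lomonaco and Ratis Laude \cite{blr}. They place two maps $f,g$ on two spheres, widen the cusps of the group picture to a positive angle so that the gluing is quasiconformal, and recover the correspondence from a pair of branched coverings. Related pairs of coverings appear in \cite{lmm2}, and the use of positive angles goes back to \cite{bllm}. We keep the two spheres and the pair of coverings. The coverings suit our problem because they survive degeneration, whereas the Bowen--Series map does not in general descend to a degenerate limit set.

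Our surgery also involves a positive angle, and the main step is to let this angle tend to zero uniformly in the group (Theorem~\ref{D}). Its proof uses geometric limits as in McMullen's inflexibility theorem \cite{mcm}, and local approximation by similarities in the spirit of Tukia and V\"ais\"al\"a \cite{tv}.

\subsection{Questions}

We do not settle the following points, the first two of which are also raised in \cite{lmm1}.
\begin{enumerate}
\item \emph{Size.} Do the limit sets have zero area, and dimension two in the degenerate case?
\item \emph{Continuity.} Can the groups $G$ and $G^*$ of Proposition~\ref{prop.limit} differ? This would be a discontinuity of Kerckhoff--Thurston type.
\item \emph{Other maps.} Which polynomials outside the principal hyperbolic component have an algebraic mating with a given degenerate group?
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec.prelim} introduces the maps, groups and correspondences, and proves a lemma on winding around cusps. Section~\ref{sec.zip} contains the distortion estimate. Section~\ref{sec.A} proves Theorem~\ref{A}, and Section~\ref{sec.B} proves Theorems~\ref{B} and~\ref{C}.

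\section{Maps and groups}\label{sec.prelim}

Diameters are spherical unless stated otherwise, and $\|a-b\|$ is the uniform spherical distance between two maps. We write $o$ for the center of $\Hy$. Constants $C$ depend only on $k$.

\subsection{The maps}

Let $\Pi_0\subset\D$ be the regular ideal $k$-gon. Let $r_1,\dots,r_k$ be the reflections in its sides, and $I_1,\dots,I_k\subset\s$ the arcs cut off by these sides. The images of $\Pi_0$ under the reflection group are the \emph{tiles}, and their vertices are the \emph{cusps}. Put $\Pi_1=r_k\Pi_0$ and $\gamma_j=r_kr_j$. The $\gamma_j$ generate a group $\Gamma$ with fundamental domain $\Pi_0\cup\Pi_1$ and quotient $\Sigma$.

Define $E_0=\gamma_j$ on $I_j$, and $E_1=\gamma_j^{-1}$ on $r_kI_j$. The same formulas define $E_i$ on $\D\setminus\Pi_i$. On the circle both maps are coverings of degree $k-1$, and
\begin{equation}\label{eq.branches}
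E_0(\xi)=\gamma_j\xi\quad(\xi\in I_j),\qquad E_1(\gamma_j\xi)=\xi\quad(\xi\notin I_j).
\end{equation}
Each of the pairs $(E_0,E_1)$ and $(f,g)$ is an expansive covering that exchanges two circles. Hence there are orientation-preserving circle homeomorphisms $\chi_0,\chi_1$ with
\begin{equation}\label{eq.chi}
\chi_1E_0=f\chi_0,\qquad \chi_0E_1=g\chi_1 .
\end{equation}
We fix one such pair.

\subsection{The groups}

A point $G\in\Bb$ is a faithful discrete representation of $\Gamma$ with an equivariant conformal embedding $\phi_G:\D\to\Ch$, normalized by $\phi_G(z)=1/z+O(z)$. We use the same letters for elements and cusps of $\Gamma$ and of $G$. Put $\Omega_G=\phi_G(\D)$ and $K_G=\Ch\setminus\Omega_G$. The limit set is $\Lambda_G=\partial\Omega_G$. We use the following known results.

\begin{enumerate}[(K1)]
\item The set $\Bb$ is compact. The components of $\Int K_G$ are Jordan domains with diameters tending to zero, and $\Int K_G/G$ is a finite union of surfaces of finite type \cite{bers,maskit}. The map $\phi_G$ extends continuously to $\overline\D$ \cite{mj1,mj2}.

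\item Let $G_n$ be conjugates of groups in $\Bb$. Suppose that $o$ stays within bounded distance of the convex hulls, with injectivity radius bounded below. Then a subsequence converges geometrically to a non-elementary Kleinian group, the limit sets converge, and the limiting limit set carries no invariant line field. This is \cite[Chapter 2]{mcm}, which applies because the injectivity radius is uniformly bounded above on the convex cores \cite{bowditch}.

\item The augmented convex core of $\Hy/G$, which contains the convex core and the thin parts, is $C$-bilipschitz to a model in $\Sigma\times\mathbb R$, compatibly with markings \cite[\S8]{minsky}, \cite{bcm}. The model consists of tubes and blocks. A tube is the product of an interval with an annulus around a simple closed curve, and peripheral tubes correspond to standard cusp neighborhoods. Up to homeomorphisms of $\Sigma$, the internal blocks have finitely many marked isometry types. The boundary blocks are built on the conformal boundary, and consist of thickened pairs of pants of bounded geometry and annuli adjacent to tubes.

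\item The set $\Bb$ is invariant under quasiconformal deformations supported in $\Int K_G$. Each $G\in\Bb$ is a limit of groups $G_n\in\B$ such that every compact subset of $\Int K_G$ eventually lies in $K_{G_n}$. Indeed, by \cite{ohshika,bcm}, a group with a simply connected invariant component covering $\Sigma$ is a limit of geometrically finite such groups in which the surfaces $\Int K_G/G$ appear unchanged. These are reached from $\B$ by pinching \cite{abikoff}. In both steps the Riemann maps of the components converge.

\item Two groups in $\Bb$ that are conjugate by an orientation-preserving homeomorphism of $\Ch$ are quasiconformally conjugate \cite[Rigidity Theorem]{bcm}. Their limit sets carry no invariant line fields \cite{sullivan}.
\end{enumerate}

For each cusp $p$, choose an upper half-plane coordinate $\omega_p$ on $\D$ in which $p=\infty$ and the sides ending at $p$ are the lines $\re\omega_p\in\frac12+\mathbb Z$. The stabilizer of $p$ is generated by $\omega_p\mapsto\omega_p+2$. Every tile $b$ lies in a strip $|\re\omega_p-n|\le\frac12$, and we denote this integer $n$ by $n_p(b)$.

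Let $\zeta_p$ be a M\"obius coordinate on the sphere of $G$ in which the same generator is translation by $2$. In the variables $e^{\pi i\omega_p}$ and $e^{\pi i\zeta_p}$, the map $\phi_G$ becomes a univalent function on the disk. We normalize $\zeta_p$ so that this function has derivative $1$ at $0$. By Koebe's theorems,
\[ \{\im\zeta_p>1\}\subset\Omega_G,\qquad \zeta_p\circ\phi_G=\omega_p+O(e^{-\pi\im\omega_p})\quad(\im\omega_p\ge1). \]
Fix a large absolute constant $s_0$. Interpolating in the strips $s_0\le\im\omega_p\le s_0+1$ gives an equivariant $2$-quasiconformal map $\kappa_G:\D\to\Omega_G$ that equals $\phi_G$ below these strips and $\zeta_p^{-1}\omega_p$ above them. It depends continuously on $G$, and has the same boundary values as $\phi_G$.

For a large parameter $s$, let
\[ D_p=\{\im\zeta_p>s\}, \]
and let $H_p\subset\Hy$ be the half-space over this round disk. In upper half-space coordinates $(\zeta_p,t)$, put $V_p=\{\im\zeta_p>s_0\}\cup\{t>2\}$. By Shimizu's lemma, applied in $\D$ and in $\Hy$, the sets $V_p$ are pairwise disjoint. They are permuted by $G$, and $d(H_p,\Hy\setminus V_p)\ge\log s-C$. Consequently
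\begin{equation}\label{eq.far}
d(x,H_p)\ge\log s-d(x,\gamma x)-C\qquad\text{whenever }\gamma\in G,\ \gamma p\ne p .
\end{equation}
So for large $s$, a point that two non-commuting elements move by a bounded amount is far from every $H_p$.

\subsection{Winding around the cusps}

The number $|n_p(b)-n_p(b')|$ counts the sides ending at $p$ that separate $b$ from $b'$. The next lemma relates this winding to distance in $\Hy$. It is our only use of (K3).

\begin{lema}\label{lem.wind}
For every $\rho$ there is $N$ such that the following hold for all $G\in\B$.
\begin{enumerate}[(a)]
\item If $\gamma\in G$ and $d(o,\gamma o)\le\rho$, then $|n_p(\Pi_0)-n_p(\gamma\Pi_0)|\le N$ for all $p$.
\item Let $s\ge N$, let $b,b'$ be tiles, and let $Y$ be a set of cusps with $|n_p(b)-n_p(b')|\ge N$. Suppose that any $p,q\in Y$ are joined by a chain $x_0\in H_p,\ x_1,\dots,\ x_M\in H_q$, with $M\ge1$, in which consecutive points are either within $\rho$ of each other or within $\rho$ of the same half-space $H_{p'}$. Then $\#Y\le6M$.
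\end{enumerate}
\end{lema}

\begin{proof}
Lift the model to the universal cover. The \emph{marker} of a lifted tube is the set of one or two fixed points in $\s$ of its stabilizer. To each $x\in\Hy$ assign, equivariantly, a marker $\beta(x)$ as follows. Project $x$ to the convex hull. If the projection lies in a tube, use that tube. Otherwise use a non-peripheral tube at bounded distance within the block.

Call two lifted tubes neighbors if an arc of length at most $C$ joins them inside one internal block, or inside one pair of pants of a boundary block. By (K3), the markers of neighbors form finitely many configurations $X$, up to lifts of homeomorphisms of $\Sigma$. For a fixed $X$, the Euclidean diameter of $\omega_p(X)$ is bounded over all cusps $p\notin X$, because geodesics joining points of $X$ go only boundedly far into those cusps. A lifted homeomorphism commutes with translation by $2$ in the coordinates $\omega_p$, so it changes these diameters by at most $2$. The bound is therefore uniform.

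Suppose $d(x,x')\le\rho$, and let $p\notin\beta(x)\cup\beta(x')$. Join the projections of $x$ and $x'$ by a geodesic, replacing any passage through the tube of $p$ by a horocyclic detour. This path has bounded length. It gives a chain of boundedly many successive neighbors, none of which is the tube of $p$. Hence
\begin{equation}\label{eq.marker}
\diam_{\rm Eucl}\omega_p\big(\beta(x)\cup\beta(x')\big)\le N_1(\rho).
\end{equation}

(a) One boundary block is built on the fixed surface $\Sigma$. Its lift contains a point $x$ whose marker is non-peripheral and belongs to a finite list independent of $G$, and which the $\gamma_j$ move by bounded amounts. By compactness of $\Bb$, the distance $d(o,x)$ is bounded. Moreover $\omega_p(\beta(x))$ is within bounded distance of $n_p(\Pi_0)$ for all $p$. Apply \eqref{eq.marker} to $x$ and $\gamma x$.

(b) The limit set lies in $\{\im\zeta_p\le1\}$. By Schwarz's lemma it has a point with $\im\zeta_p\ge0$, together with all its translates. So $H_p$ projects to points of the hull of height $t\ge s/C$. For large $s$ it follows that $\beta=\{p\}$ on the $\rho$-neighborhood of $H_p$. Thus every set $X_l=\beta(x_{l-1})\cup\beta(x_l)$ satisfies \eqref{eq.marker}.

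The sides separating $b$ from $b'$ are linearly ordered. Those ending at a given cusp form an interval, and two such intervals share at most one side. This orders $Y$ as $p_1,\dots,p_m$. Choose a side $e_j$ in the interior of the interval of $p_j$, and take a chain from $p_1$ to $p_m$. For every $j$, some $X_l$ meets both closed arcs cut off by $e_j$.

Suppose that the same $X_l$ does so for $j$ and $j'$, and let $j<j''<j'$. Then $X_l$ has points on both sides of the whole interval of $p_{j''}$. If $N>N_1+1$, then \eqref{eq.marker} forces $p_{j''}\in X_l$. Since $X_l$ has at most four points, $j'-j\le5$. Hence $m\le6M$.
\end{proof}

\subsection{Correspondences}

\begin{deft}\label{def.mating}
Let $R_0,R_1$ be rational maps of degree $k$, and let $\cC=(R_0,R_1)(\Ch)\subset\Ch\times\Ch$. We call $F=\Cov_0^{R_1}\circ\Cov_0^{R_0}$ a \emph{mating} between $(f,g)$ and $G$ if, for $i=0,1$, there are
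\begin{itemize}
\item an embedding $h_i:K_G\to\Ch$ that is conformal on $\Int K_G$, and
\item a conformal isomorphism $\psi_i:\D\to\Ch\setminus h_i(K_G)$, continuous on $\overline\D$, with $\psi_i\chi_i=h_i\phi_G$ on $\s$,
\end{itemize}
such that
\begin{equation}\label{eq.curve}
\cC=\{(\psi_0u,\psi_1fu)\}_{u\in\D}\ \cup\ \{(\psi_0gu,\psi_1u)\}_{u\in\D}\ \cup\ \bigcup_{j=1}^k\{(h_0z,h_1\gamma_jz)\}_{z\in K_G}.
\end{equation}
The \emph{limit set} of $F$ is $R_0^{-1}(h_0\Lambda_G)$.
\end{deft}

The curve has $k$ points over a generic point of either factor. So the dynamical sphere is its normalization, and the two covering correspondences exchange points that share a coordinate. Thus a branch of $F$ acts as $f\circ g$ on the second disk of \eqref{eq.curve}, and a branch of $F^{-1}$ acts as $g\circ f$ on the first. On the copies of $K_G$, the branches of $F$ are the maps $\gamma_l^{-1}\gamma_j$.

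We normalize $\psi_i(u)=1/u+O(u)$. The two branches of $\cC$ at $(\infty,\infty)$ are distinguished by their slopes. By uniqueness of Koenigs and B\"ottcher coordinates, they determine $\psi_0$ and $\psi_1$. We therefore identify a marked mating with its curve, and take closures in the space of curves of bidegree $(k,k)$.

\begin{prop}\label{prop.interior}
For $G\in\B$ the mating exists and is unique.
\end{prop}

\begin{proof}
By \cite{lmmn}, $\chi_i^{-1}$ extends to a David homeomorphism of $\D$, and the image of a circle under a David homeomorphism of the sphere is locally conformally removable. So for Fuchsian $G$ the pair $(h_i,\psi_i)$ exists and is unique, and $h_i(\Lambda_G)$ is locally removable. A quasiconformal deformation gives the same for every $G\in\B$; see also \cite{mm1}.

Glue the $k+2$ closed disks of \eqref{eq.curve} according to \eqref{eq.branches}. The first two are $k$-gons and the others are bigons placed between them, so we obtain a sphere. Both projections are branched coverings of degree $k$, with simple critical points at the $k$ vertices. Their other critical points are those of $g$ and of $f$, respectively. Pull back the complex structure by the first projection. The second is then holomorphic off the edges, and hence everywhere by removability.
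\end{proof}

\section{Zipping surgery}\label{sec.zip}

In this section $G\in\B$, and $b$ is $\Pi_0$ or $\Pi_1$. We squeeze every disk $D_p$ to a lens of small angle, and compare the result with the effect of squeezing a single disk. The argument has four steps:
\begin{itemize}
\item we assume that the two are close at every location and scale;
\item we deduce that $G$ still acts almost conformally, apart from lenses of small total diameter;
\item we use rigidity of geometric limits to improve the assumed bound;
\item we decrease the angle continuously, starting from the trivial surgery.
\end{itemize}

\subsection{Lenses and charts}

For $\theta\in[0,\pi]$, put $\lambda=2\pi/(\pi+\theta)$ and
\[ J^\theta(re^{i\alpha})=\begin{cases} r^\lambda e^{i\lambda\alpha}, & -\pi\le\alpha\le0,\\ r^\lambda e^{i\lambda\theta\alpha/\pi}, & 0\le\alpha\le\pi.\end{cases} \]
This map is conformal on the lower half-plane. It is quasiconformal for $\theta>0$, and $J^\pi=\id$. The map $J^0$ collapses the semicircles about $0$ in the upper half-plane, and so zips the real line to itself. Set
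\[ J_p=J^\theta(\zeta_p-n_p(b)-is). \]
For $\theta>0$, the \emph{zipping map} $Z$ is a quasiconformal homeomorphism of $\Ch$ that has the Beltrami coefficient of $J_p$ on each $D_p$, and coefficient zero elsewhere.

A \emph{chart} is either a M\"obius map, or a map $mJ_p$ with $m$ M\"obius. In the second case $p$ is its \emph{index}. Define the size, defect and error of a chart by
\[ \size(c)=\diam c(D_p),\qquad \dft(c)=\sup_{q\ne p}\diam c(D_q),\qquad \err(c)=\inf_{m\text{ M\"obius}}\|mZ-c\| . \]
For a M\"obius chart $A$, the size is zero and the supremum is over all cusps. Its \emph{viewpoint} is $x=A^{-1}(o)$, and $\diam A(D_q)\asymp e^{-d(x,H_q)}$.

\begin{ateo}\label{D}
For every $\eps>0$ there are $\delta>0$ and $s_1$ such that, for all $s\ge s_1$, $G\in\B$ and $\theta\in(0,\pi]$,
\begin{equation}\label{H}
\dft(c)\le\delta\ \Longrightarrow\ \err(c)<\eps .
\end{equation}
\end{ateo}

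Call a chart \emph{sharp} if its defect is at most $s^{-1/4}$.

\begin{lema}\label{lem.chart}
The following hold for large $s$, with a constant $C_1$ independent of $G$ and $\theta$.
\begin{enumerate}[(a)]
\item A chart of index $p$ and size $\sigma$ is within $C_1\sigma$ of a M\"obius map $A$ with $\diam A(D_p)\asymp\sigma$. Conversely, a M\"obius map with $\diam A(D_p)=\sigma$ is within $C_1\sigma$ of a chart of index $p$ and size $\asymp\sigma$.
\item Every chart $c$ is within $C_1(\dft(c)+s^{-1/2})$ of a sharp chart.
\end{enumerate}
\end{lema}

\begin{proof}
(a) We may assume that $\sigma$ is small and that the image of $D_p$ is near $0$. Given one of $c$ and $A$, choose the other so that $cA^{-1}(z)=z+O(1/z)$. This function is univalent outside the disk $A(D_p)=B(a,r)$. So its omitted set lies in $\overline B(a,2r)$ and has diameter at least $2r$. The maximum principle gives $|cA^{-1}(z)-z|\le3r$ everywhere.

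(b) For $q\ne p$, the disk $D_q$ lies in $\{\im\zeta_p\le s_0\}$. It is disjoint from its translate, so its Euclidean diameter is at most $2$. Hence $D_q$ is separated from $D_p$ by an annulus of modulus at least $(\log s-C)/2\pi$, on which $J_p$ is conformal. It follows that $\size(c)\dft(c)\le C/s$ for every chart.

If $\size(c)\ge s^{-1/2}$, then $c$ is sharp. Otherwise use (a) to replace $c$ by a M\"obius chart $A$. If $A$ is not sharp, apply the converse in (a) to a disk with $\diam A(D_q)>s^{-1/4}$. The resulting chart is sharp.
\end{proof}

We also need three facts about limits of maps.

\begin{lema}\label{lem.limits}
There is $\eps_0>0$ such that the following hold for orientation-preserving maps.
\begin{enumerate}[(a)]
\item Let $\Psi_n$ be homeomorphisms of $\Ch$ with $\|\Psi_n-\id\|<\eps_0$. Suppose that for each M\"obius map $u$ and all large $n$, some M\"obius map $m$ satisfies $\|m\Psi_n-u\|<\eps_0$. Then a subsequence converges uniformly to a quasiconformal homeomorphism.
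\item Let continuous maps $\Psi_n$ converge uniformly to a bounded function $\Psi$ on a disk $U$, and let $r_n,\eta_n\to0$. Suppose that on every $B(z,r_n)\subset U$ there is an affine map $aw+a'$ with $|\Psi_n(w)-aw-a'|\le\eta_n|a|r_n$. Then $\Psi$ is holomorphic.
\item Let $\Psi_n$ be a $(1+o(1))$-quasiconformal embedding of the complement of finitely many compact sets, the sum of whose diameters tends to zero. If $\Psi_n$ converges uniformly to a homeomorphism $\Psi$ of $\Ch$, then $\Psi$ is M\"obius.
\end{enumerate}
\end{lema}

\begin{proof}
(a) After a small rotation, $\Psi_n$ fixes $\infty$. Take $u(w)=(w-z)/r$. Then $m$ nearly fixes $\infty$, so there is an affine map $L$ with $|L\Psi_n(w)-w|\le r/100$ on $B(z,r)$. The derivatives of $L$ for the radii $r$ and $r/2$ have ratio between $0.9$ and $1.1$ in modulus. Iterating this comparison gives local boundedness and equicontinuity on $\C$. A limit satisfies the same estimate on every disk, so it is injective with bounded linear dilatation. It is therefore a quasiconformal homeomorphism of $\C$, and the convergence is uniform on the sphere.

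(b) Convolve $\Psi_n$ with a smooth bump of radius $r_n$. The results converge to $\Psi$ and satisfy $|\bar\partial|\le C\eta_n|\partial|$. A bounded limit of such quasiregular maps is holomorphic.

(c) Work on a disk where $\Psi$ is bounded. The area formula gives $\bar\partial\Psi_n\to0$ in $L^2$. Choose cutoffs $\tau_n$ that vanish near the exceptional sets, with $\tau_n\to1$ in measure and $\int|\nabla\tau_n|\to0$. For a test function $\varphi$, integration by parts against $\tau_n\varphi$ gives $\int\Psi\,\bar\partial\varphi=0$.
\end{proof}

\subsection{Approximate symmetries}

Fix a small absolute constant $\sigma_0$, then $\eps\ll\min(\sigma_0,\eps_0)$, and put $\delta=\eps/(16C_1)$. In this subsection we \emph{assume} \eqref{H}, and take $s$ large. Call M\"obius maps $m,m'$ \emph{adjacent} if $m'm^{-1}$ is $2$-bilipschitz.

\begin{lema}\label{lem.view}
For every M\"obius map $m$ there is a sharp chart $c_m$ with $\|mZ-c_m\|\le2\eps$. Call $m$ \emph{flat} if $\size(c_m)\le\sigma_0$, and in that case let $A_m$ be the M\"obius approximation to $c_m$ from Lemma~\ref{lem.chart}(a). For adjacent $m,m'$:
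\begin{enumerate}[(i)]
\item if both are flat, the viewpoints of $A_m$ and $A_{m'}$ are within distance $C$;
\item if $m$ is not flat and $c_m$ has index $p$, then so does $c_{m'}$. If moreover $m'$ is flat, the viewpoint of $A_{m'}$ is within $C$ of $H_p$.
\end{enumerate}
\end{lema}

\begin{proof}
Sharp charts exist, so by \eqref{H} some $m$ has a chart $c_m$. Given such an $m$, use \eqref{H} to choose $\tilde m$ with $\|\tilde mZ-c_m\|<\eps$. Then $\|m\tilde m^{-1}-\id\|\le3\eps$. If $m'm^{-1}$ is $1.1$-bilipschitz, then $u=m'\tilde m^{-1}$ is $1.5$-bilipschitz, and $\|m'Z-uc_m\|\le1.5\eps$. By Lemma~\ref{lem.chart}(b), $uc_m$ is within $\eps/2$ of a sharp chart. Such steps reach every M\"obius map.

For adjacent maps we have $\|c_{m'}-m'm^{-1}c_m\|\le6\eps$, which gives (i). In (ii) it gives $\diam c_{m'}(D_p)\ge\sigma_0/4$. Since $c_{m'}$ is sharp, its index is $p$. The last claim follows from Lemma~\ref{lem.chart}(a).
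\end{proof}

The surgery is not $G$-invariant, because the centers $n_p(b)$ depend on $b$. The next lemma confines the failure to a sparse set of lenses.

\begin{lema}\label{lem.sym}
Let $\gamma\in G$. Then $Z\gamma Z^{-1}$ is conformal outside finitely many of the sets $Z(\overline{D_p})$. Moreover, there are a finite set $Y$ of cusps and a $(1+Cs^{-1/2})$-quasiconformal map $T$, supported in finitely many half-planes $\{\im\zeta_p>s_0\}$, such that
\[ \Phi_\gamma=Z\gamma T^{-1}Z^{-1} \]
is $(1+Cs^{-1/2})$-quasiconformal outside $\bigcup_{p\in Y}Z(\overline{D_p})$. For all M\"obius maps $m$ and all $\alpha>0$,
\begin{equation}\label{eq.sparse}
\sum_{p\in Y}\big(\diam mZ(D_p)\big)^\alpha\le C_\alpha .
\end{equation}
\end{lema}

\begin{proof}
The map $Z\gamma$ is the zipping map defined with the tile $b'=\gamma^{-1}b$. Only finitely many of the integers $a_p=n_p(b)-n_p(b')$ are nonzero, which proves the first claim. Let $Y=\{p:|a_p|>\sqrt s\}$. For $p\notin Y$, define $T$ on $\{\im\zeta_p>s_0\}$ by
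\[ \zeta_p\mapsto\zeta_p+a_p\min\Big(1,\frac{\im\zeta_p-s_0}{s-s_0}\Big), \]
and let $T$ be the identity elsewhere. Then $ZT$ and $Z\gamma$ have the same Beltrami coefficient on $D_p$ for $p\notin Y$. This gives the bound for $\Phi_\gamma$.

Let $Y_\rho$ consist of those $p\in Y$ with $\diam mZ(D_p)\ge e^{-\rho}$. For $p,q\in Y_\rho$ there are successively adjacent maps $m_0,\dots,m_M$, with $M\le C(\rho+1)$, such that $m_0Z(D_p)$ and $m_MZ(D_q)$ have diameter at least $1$. The end maps are not flat, and their charts have indices $p$ and $q$. If $m_l$ is flat, let $x_l$ be the viewpoint of $A_{m_l}$. Otherwise let $x_l$ be any point of the half-space of its index. By Lemma~\ref{lem.view}, this is a chain as in Lemma~\ref{lem.wind}(b), with steps bounded by $C$. Hence $\#Y_\rho\le C(\rho+1)$, and \eqref{eq.sparse} follows.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

\begin{prop}\label{prop.improve}
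Let $Z_n$ be zipping maps satisfying \eqref{H}, with $s_n\to\infty$ and arbitrary $G_n,\theta_n$. If $c_n$ are charts with $\dft(c_n)\to0$, then $\err(c_n)\to0$.
\end{prop}

\begin{proof}
We pass to subsequences freely. Postcompose $Z_n$ so that $\Psi_n=Z_nc_n^{-1}$ is within $\eps$ of the identity. For each M\"obius map $u$, \eqref{H} eventually applies to $uc_n$. By Lemma~\ref{lem.limits}(a), $\Psi_n$ converges uniformly to a quasiconformal map $\Psi$. It suffices to prove that $\Psi$ is conformal almost everywhere.

If $\size(c_n)\to0$, then by Lemma~\ref{lem.chart}(a) we may take $c_n$ to be M\"obius, and after conjugating $G_n$ we may take $c_n=\id$. This leaves three cases.

\smallskip
\emph{Case 1: $c_n=\id$, and the injectivity radius at $o$ is bounded below.} The disks $D_p$ touch the limit set, and their diameters tend to zero. So $\Psi$ is conformal off the Hausdorff limit $\Lambda$ of the limit sets. If the convex hulls move away from $o$, then $\Lambda$ is a point and we are done. Otherwise (K2) applies, and $\Lambda$ is the limit set of a geometric limit $G_\infty$.

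Let $\gamma_n\in G_n$ converge to $\gamma\in G_\infty$. The maps $T_n$ of Lemma~\ref{lem.sym} fix the limit sets pointwise, and their dilatations tend to $1$. So $T_n\to\id$, and $\Phi_{\gamma_n}\to\Psi\gamma\Psi^{-1}$. The largest diameter of a set $Z_n(D_p)$ tends to zero. By \eqref{eq.sparse} with $\alpha=\frac12$, so does the sum of the diameters of the exceptional sets. Lemma~\ref{lem.limits}(c) shows that $\Psi\gamma\Psi^{-1}$ is M\"obius. Thus the Beltrami coefficient of $\Psi$ is $G_\infty$-invariant and supported on $\Lambda$. It vanishes by (K2).

\smallskip
Case 1 holds for arbitrary sequences, and hence uniformly over viewpoints with a given lower bound on the injectivity radius. In the remaining cases we apply it at a smaller scale. We may assume that $\Psi_n(\infty)=\infty$.

\smallskip
\emph{Case 2: $c_n=\id$, and $o$ lies at depth tending to infinity in a Margulis tube.} Let $U\subset\C$ be a small disk whose closure avoids the limits of the endpoints of the axis. For $z\in U$ and $t\le1$, the point $(z,t)$ is farther from the axis than $o$ by $\log(1/t)+O(1)$. So above each $z\in U$ there is a point of the boundary of the tube, at a height comparable to a number $r_n\to0$ that does not depend on $z$.

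These points have injectivity radius bounded below. By \eqref{eq.far}, their distance from all the $H_p$ tends to infinity. By Case 1, in the coordinate $(w-z)/r_n$ the map $\Psi_n$ is, after postcomposition with a M\"obius map, within $o(1)$ of the identity. This M\"obius map nearly fixes $\infty$, so it can be taken affine. By Lemma~\ref{lem.limits}(b), $\Psi$ is holomorphic on $U$.

\smallskip
\emph{Case 3: either $c_n=\id$ and $o$ lies at depth tending to infinity in a cusp $p=p_n$, or $c_n$ has index $p=p_n$ and size bounded below.} The boundary of the lens $c_n(D_p)$ lies on two circles, so its Hausdorff limit has zero area. Let $U=B(z_0,r)$ be a disk such that $B(z_0,4r)$ misses this limit. If $U$ lies inside the lens, then $\Psi_n$ is conformal on $U$.

Otherwise $\xi_n=\zeta_pc_n^{-1}$ is univalent on $B(z_0,3r)$, with values in $\{\im\zeta<s_n\}$. Put $r_n=1/|\xi_n'(z_0)|$. In the first alternative $r_n\to0$. In the second, the lens has definite diameter, so Koebe's theorem gives $s_n-\im\xi_n(z_0)\asymp1/r_n$. If $r_n$ is bounded below, then $\xi_n(U)$ lies in the strip $s_0<\im\zeta<s_n$, and again $\Psi_n$ is conformal on $U$.

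It remains to treat $r_n\to0$. By Koebe's theorem, $s_n-\im\xi_n\to\infty$ uniformly on $U$. For $z\in U$, the point $(\xi_n(z),4)$ lies in $V_p$ and is far from $H_p$, so it is far from all the half-spaces. Its injectivity radius is bounded below. Hence Case 1 applies to the chart $(\zeta_p-\xi_n(z))/4$. The function $\xi_n-\xi_n(z)$ is within $o(1)$ of an affine map on $B(z,r_n)$, and its value at $\infty$ tends to $\infty$. As in Case 2, Lemma~\ref{lem.limits}(b) shows that $\Psi$ is holomorphic on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
It suffices to treat small $\eps$. By Proposition~\ref{prop.improve}, for large $s$ the assumption \eqref{H} implies that all sharp charts have error at most $\eps/4$. By Lemma~\ref{lem.chart}(b), it then implies
\begin{equation}\label{eq.better}
\dft(c)\le2\delta\ \Longrightarrow\ \err(c)\le\eps/2 .
\end{equation}
Replacing $\theta$ by $\theta'<\theta$ postcomposes $Z$ and each $J_p$ with a $(\theta/\theta')$-quasiconformal map. In any coordinate, such a map can be normalized to be uniformly close to the identity when $\theta/\theta'$ is close to $1$. So there is $\eta=\eta(\eps)>0$ such that \eqref{eq.better} for $\theta$ implies \eqref{H} for all $\theta'\in[(1-\eta)\theta,\theta]$. For $\theta=\pi$ all errors vanish. By induction, \eqref{H} holds for every $\theta>0$.
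\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec.A}

The generators move $o$ by a bounded amount, so by \eqref{eq.far} the identity chart has defect $O(1/s)$. Using Theorem~\ref{D}, we normalize the zipping maps so that $\|Z-\id\|\to0$ uniformly as $s\to\infty$. In this section $s$ is large and fixed, and bounds may depend on it.

A \emph{limit zipping map} for $G\in\Bb$ is a uniform limit of normalized zipping maps with $G_n\to G$ and $\theta_n\to0$. A uniform limit of such maps is again one.

\begin{lema}\label{lem.equi}
The normalized zipping maps are equicontinuous. If $Z$ is a limit zipping map for $G$, then every nontrivial fiber of $Z$ lies in a single component of $\Ch\setminus\Lambda_G$. If $G_n=G\in\B$ for all $n$, this component is $\Omega_G$.
\end{lema}

\begin{proof}
We first show that the M\"obius map $\zeta_p-n_p(b)$ is bounded when $d(o,H_p)$ is bounded. The point $o$ is then within bounded distance of both $H_p$ and $\Hy\setminus V_p$. So it is within bounded distance of a point $x=(n,1)$ in the coordinates $(\zeta_p,t)$, with $n\in\mathbb Z$. Let $\gamma$ carry $\Pi_0$ or $\Pi_1$ to the tile at $p$ in the $n$-th strip. Then $\gamma^{-1}x$ lies in a fixed compact set, so $d(o,\gamma o)$ is bounded. By Lemma~\ref{lem.wind}(a), $n-n_p(b)$ is bounded, as required.

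Let $\hat c_m$ be $A_m$ if $m$ is flat, and $c_m$ otherwise. By the choice of $\sigma_0$ and $\eps$, we have $\|mZ-\hat c_m\|\le1/100$. We claim that, for bounded $m$, we can write $\hat c_m=m'J^{\theta'}m''$ with $m',m''$ bounded and $\theta'\in\{\theta,\pi\}$.

Join the identity, which is flat, to $m$ by boundedly many adjacent maps, and use induction. At a non-flat step of index $p$, Lemma~\ref{lem.view}(ii) shows that the last flat viewpoint is near $H_p$. So $d(o,H_p)$ is bounded, and hence so is $m''$. At a flat step take $m''=\id$. In both cases $\hat c_m$ is uniformly close to a bounded M\"obius image of its predecessor. An unbounded sequence of factors $m'$ would make it nearly constant off a small neighborhood of a point or an arc, which is impossible. This proves the claim.

If $Z(z)$ and $Z(z')$ are a definite distance apart, a bounded $m$ moves them a distance $1$ apart. By the claim, $z$ and $z'$ are a definite distance apart. This is equicontinuity.

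Now let $Z$ be a limit, and $X=Z^{-1}(y)$ a nontrivial fiber. Rotate so that $y=0$, and put $m_l(w)=2^lw$. Along a subsequence, for each $l$ the maps $\hat c_{m_l}$ are eventually of the same type, and converge to a map $\hat c_l$. Let $\mathcal A=\{\frac12<|w|<2\}$. The sets $\hat c_l^{-1}(\mathcal A)$ avoid $X$, and lie in closed neighborhoods of $X$ that decrease to $X$.

Suppose that infinitely many steps are flat. The corresponding sets are round annuli of fixed modulus that separate $X$ from a fixed open set. They therefore have area bounded below, which is a contradiction.

So by Lemma~\ref{lem.view}(ii), for large $l$ we have $\hat c_l=m_l'J$ for a single map $J=\lim J_{p_n}$. The same area argument, applied to the annuli $(m_l')^{-1}(\mathcal A)$, shows that $J(X)$ is a point. Hence $X$ lies in a semicircle collapsed by $J$. This semicircle lies inside the limit of the half-planes $\{\im\zeta_{p_n}>1\}$, and that open half-plane misses $\Lambda_G$. For a constant sequence of groups, $p_n$ takes finitely many values, so the semicircle lies in $\Omega_G$.
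\end{proof}

Let $\Delta_i$ be the Riemann surface obtained from $\D$ by collapsing the semicircles about $n_p(\Pi_i)+s\sqrt{-1}$ in each horoball $\{\im\omega_p\ge s\}$. The map $J^0$ supplies the coordinate along the seams. Let $Z_i$ be a limit zipping map for the tile $\Pi_i$. Before the limit is taken, $ZJ_p^{-1}$ is conformal on $J_p(\{\im\zeta_p>s_0\})$. So $Z_i\kappa_G$ induces a $2$-quasiconformal homeomorphism $\Delta_i\to Z_i(\Omega_G)$. Taking $G$ Fuchsian shows that $\Delta_i$ is a disk with ideal boundary $\s$.

\begin{lema}\label{lem.straight}
The maps $\chi_i$ extend to quasiconformal homeomorphisms $\Delta_i\to\D$ that satisfy \eqref{eq.chi} outside compact sets.
\end{lema}

\begin{proof}
Let $U_i\subset\Delta_i$ be the image of $\Pi_i$ with the horoballs removed. Let $U_i'$ be the corresponding image of $\Pi_i$ together with its $k$ neighbors. These are closed quasidisks, and $U_i\subset\Int U_i'$.

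The map $E_i$ respects the zipping. At a cusp that is not a vertex of $\Pi_i$, it sends center to center. At a vertex of $\Pi_i$, in coordinates centered at the base tiles, it is $\omega-1$ on the right and $\omega+1$ on the left. This is compatible with the identification $x\sim-x$ on the horocycle. Hence $E_i$ induces a holomorphic covering of annuli $\Delta_i\setminus U_i'\to\Delta_{1-i}\setminus U_{1-i}$, of degree $k-1$.

The maps $f$ and $g$ give coverings of the same kind over $\{r<|u|<1\}$, for $r$ close to $1$. We now apply the pull-back argument of \cite{dh} on two disks at once, as in \cite[Lemma 4.2]{blr}. Start with homeomorphic extensions of the $\chi_i$ that map $U_i$ quasiconformally onto $\{|u|\le r\}$. Take their lifts with boundary values $\chi_i$, and interpolate quasiconformally on $U_i'\setminus U_i$ without changing the isotopy class. Repeated lifting does not increase the dilatation, and converges to the required maps.
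\end{proof}

Let $G\in\B$, and take limit zipping maps $Z_0,Z_1$ along the constant sequence. Choose a quasiconformal map $Q_i$, conformal almost everywhere on $Z_i(K_G)$, that makes $Q_iZ_i\kappa_G\chi_i^{-1}$ conformal and normalized. Its dilatation is bounded independently of $G$. By the uniqueness of $(h_i,\psi_i)$ in Proposition~\ref{prop.interior},
\begin{equation}\label{eq.factor}
h_i=Q_iZ_i|_{K_G},\qquad \psi_i=Q_iZ_i\kappa_G\chi_i^{-1}.
\end{equation}
Write $\hat h_i=Q_iZ_i$. By Lemma~\ref{lem.straight} and \eqref{eq.branches},
\begin{equation}\label{eq.oncurve}
(\hat h_0z,\hat h_1\gamma_jz)\in\cC\qquad\text{for }z\notin\kappa_G(\mathcal E).
\end{equation}
Here $\mathcal E$ is the union of a fixed compact subset of $\D$ and the closed horoballs at the vertices of $\Pi_0$. Outside $\hat h_0\kappa_G(\mathcal E)$, the map $\hat h_1\gamma_j\hat h_0^{-1}$ is a continuous injective branch of $\cC$, so it is conformal.

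\begin{prop}\label{prop.limit}
Let $G_n\in\B$ converge to $G\in\Bb$. Along a subsequence, the suitably normalized maps $R_{0,n},R_{1,n}$ converge to rational maps of degree $k$. These define a mating of $(f,g)$ with a group $G^*\in\Bb$, obtained from $G$ by a quasiconformal deformation supported in $\Int K_G$. If $G_n$ is as in (K4), then $G^*=G$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.equi}, we may assume that $Z_{i,n}\to Z_i$ uniformly. The normalized maps $\psi_{i,n}$ form a normal family, so by \eqref{eq.factor} we may also assume that $Q_{i,n}$ converges to a quasiconformal map $Q_i$. Then $\hat h_i=Q_iZ_i$ embeds $\Lambda_G$. By Lemma~\ref{lem.equi}, it maps the components of $\Ch\setminus\Lambda_G$ onto the distinct components of $\Ch\setminus\hat h_i(\Lambda_G)$. The limit $\psi_i$ maps $\D$ onto $\hat h_i(\Omega_G)$. By (K1) it extends continuously, with $\psi_i\chi_i=\hat h_i\phi_G$.

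\emph{The rational maps.} Join the critical values of $g$ and the $\chi_0$-images of the vertices of $\Pi_0$ by a tree in $\overline\D$, reaching the circle along the images of the seams. The restrictions of $\psi_{0,n}$ to this tree converge uniformly to an embedding. The images contain the critical values of $R_{0,n}$, and the monodromy of $R_{0,n}$ relative to the tree does not depend on $n$. A covering with fixed monodromy depends continuously on its distinct branch values. So, after normalizing the source, $R_{0,n}$ converges to a map of degree $k$, and the $k$ critical points at the vertices stay distinct.

The same holds for $R_{1,n}$, which has the same $k$ critical points. Placing three of them at $0,1,\infty$ makes both sequences converge at once. The limit curve $\cC$ contains the two disks of \eqref{eq.curve}, and \eqref{eq.oncurve} passes to the limit.

\emph{The group.} The set $\kappa_G(\mathcal E)$ meets $K_G$ only at $k$ cusps. So for each component $W$ of $\Int K_G$, the conformal maps $\hat h_{1,n}\gamma_j\hat h_{0,n}^{-1}$ converge to a conformal map $\hat h_0(W)\to\hat h_1(\gamma_jW)$. Since $\gamma_k=\id$, we obtain a conformal action of $G$ on the union of the Jordan domains $\hat h_0(W)$, for which $\hat h_0$ is equivariant.

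On $\partial W$, the map $\hat h_0$ conjugates the two actions of the stabilizer of $W$. Both are therefore Fuchsian lattices of the same type, and this boundary map has an equivariant quasiconformal extension to $W$. Replace $\hat h_0$ on $\Int K_G$ by these extensions, chosen equivariantly, and change $\hat h_1$ so as to keep $\hat h_1\hat h_0^{-1}$. The dilatation is bounded, because there are finitely many orbits of components. The new maps are embeddings of $K_G$, because the diameters of $W$ and $\hat h_i(W)$ tend to zero.

Let $u$ be the normalized quasiconformal map whose Beltrami coefficient is theirs on $\Int K_G$ and zero elsewhere. Put $G^*=uGu^{-1}$, which lies in $\Bb$ by (K4). Composing our embeddings with $u^{-1}$ gives maps $h_i$ as in Definition~\ref{def.mating}. The right side of \eqref{eq.curve} is a closed subset of $\cC$, with $k$ distinct points over all but finitely many points of the first factor. So it equals $\cC$.

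If $G_n$ is as in (K4), then $\hat h_i$ is already conformal on $\Int K_G$, and no replacement is needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Proposition~\ref{prop.limit} to a sequence given by (K4).
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}\label{sec.B}

A \emph{limit mating} is one obtained from Proposition~\ref{prop.limit}. The matings do not depend on $s$. So, by passing to further subsequences, we can describe a given limit mating by maps $Q_iZ_i$ with $s$ as large as we wish.

Let $Z$ be a limit zipping map for $G$, rotated so as to fix $\infty$. Lemma~\ref{lem.sym} passes to the limit, since for a given $\gamma$ the finite sets of cusps in it do not depend on $n$. Call $z\in\Lambda_G$ \emph{ordinary} if no nontrivial element fixes it. All but countably many points are ordinary.

A geodesic ray to an ordinary point $z$ returns to the thick part infinitely often. By (K2), at each return two non-commuting elements have uniformly bounded displacement. Now apply \eqref{eq.far} and Theorem~\ref{D}. We find arbitrarily small radii $r$ such that, in the coordinate $(w-z)/r$ on the source and a suitable affine coordinate centered at $Z(z)$ on the target,
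\begin{equation}\label{eq.good}
\|Z-\id\|\le\eps(s),\qquad \sup_p\diam D_p\le\eps(s),
\end{equation}
where $\eps(s)\to0$ as $s\to\infty$. We call these radii \emph{good}. Since $Z$ is continuous, the scale on the target tends to zero with $r$.

\begin{prop}\label{prop.nolines}
For a limit mating, let $\mu_i$ be Beltrami coefficients supported on $\hat h_i(\Lambda_G)$, with $R_0^*\mu_0=R_1^*\mu_1$. Then $\mu_0=\mu_1=0$.
\end{prop}

\begin{proof}
For a limit zipping map $Z$, each $Z\gamma Z^{-1}$ is conformal near all but finitely many points of $Z(\Lambda_G)$. We claim that, for large $s$, these maps preserve no nonzero Beltrami coefficient $\nu$ on $Z(\Lambda_G)$.

Suppose that such a $\nu$ exists for arbitrarily large $s$. We may take $|\nu|=\frac12$ wherever $\nu\neq0$. Let $v$ be a quasiconformal map with coefficient $\nu$ that fixes $\infty$. Choose an ordinary point $z$ such that $\nu$ is nonzero and approximately continuous at $Z(z)$. At a small enough good radius, the rescaled map $v$, normalized to fix $0$ and $1$, is within $1/s$ of a real-linear map of dilatation $3$.

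Let $s\to\infty$ in these coordinates. Along a subsequence, $Z\to\id$, the maps $v$ converge to a non-conformal real-linear map $L$, and the groups converge to a non-elementary group $G_\infty$. Let $\gamma_s\to\gamma\in G_\infty$. As in Case 1 of Proposition~\ref{prop.improve},
\[ v\Phi_{\gamma_s}v^{-1}\longrightarrow L\gamma L^{-1}. \]
These maps are $(1+o(1))$-quasiconformal outside the exceptional sets, because $\nu$ is invariant on the limit set and vanishes off it. The normalized maps $v$ are uniformly $\frac13$-H\"older. So by \eqref{eq.good}, and \eqref{eq.sparse} with $\alpha=\frac16$, the sum of the diameters of the exceptional sets tends to zero. By Lemma~\ref{lem.limits}(c), $L\gamma L^{-1}$ is M\"obius. Thus every element of $G_\infty$ preserves a constant line field on $\C$, and so fixes $\infty$. This contradiction proves the claim.

The coefficients $\mu_0$ and $0$ are both invariant under the conformal germs $\hat h_0\gamma\hat h_0^{-1}$. By the claim, the pull-backs of both by $Q_0$ vanish on $Z_0(\Lambda_G)$. So the two conformal structures agree, that is, $\mu_0=0$. Hence also $\mu_1=0$.
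\end{proof}

We use two criteria for an orientation-preserving homeomorphism $\Psi$ of the sphere to be quasiconformal. By Rickman's lemma \cite{rickman}, it suffices that $\Psi$ agree with a quasiconformal map on a closed set and be conformal elsewhere. By \cite{hk,bkr}, it also suffices that, outside a countable set of points $y$, the quantity
\begin{equation}\label{eq.liminf}
\liminf_{r\to0}\frac{\max_{|w-y|=r}|\Psi(w)-\Psi(y)|}{\min_{|w-y|=r}|\Psi(w)-\Psi(y)|}
\end{equation}
be bounded by a constant.

\begin{prop}\label{prop.unique}
Two limit matings with the same group $G^*$ coincide.
\end{prop}

\begin{proof}
Use primes for the second mating. The algebraic limits $G$ and $G'$ are conjugate by a quasiconformal map $u$ with $u\phi_G=\phi_{G'}$. Fix $i$, and write $Z,Z'$ for the corresponding limit zipping maps. We first show that, for large $s$, the map $Z'uZ^{-1}$ on $Z(\Lambda_G)$ extends quasiconformally to the sphere.

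Let $W$ be a component of $\Int K_G$. Its stabilizer acts conformally on $Z(W)$. As $s\to\infty$ we have $Z\to\id$, so these marked actions converge to the action on $W$. There are finitely many orbits of components. So for large $s$, every $Z|_{\partial W}$ has a $2$-quasiconformal extension $W\to Z(W)$, and likewise for $Z'$. Use these extensions and $u$ on the domains $Z(W)$, and use $(Z'\kappa_{G'})(Z\kappa_G)^{-1}$ on $Z(\Omega_G)$. By (K1), this extends $Z'uZ^{-1}$ to a homeomorphism $\Theta$ of the sphere. Its dilatation off $Z(\Lambda_G)$ is bounded independently of $s$.

Write $\Theta=\Psi v$, where $v$ is quasiconformal with the same bound, $\Psi$ is conformal off $X=vZ(\Lambda_G)$, and both fix $\infty$. Take an ordinary point $z$ and a small good radius. Rescale so that $u$ and $v$ fix $0,1,\infty$. Conjugation by $u$ takes two non-commuting elements of bounded displacement to two such elements. So \eqref{eq.good} also holds for $Z'$, with a function $\eps(s)\to0$ that depends on the dilatation of $u$. Thus, for large $s$, the map $\Psi$ is as close as we wish to $uv^{-1}$ on $X$. The maps $uv^{-1}$ range over a compact family of quasiconformal maps.

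We now bound $|\Psi(w)|$ for $|w|=1$. This is immediate if $w\in X$, so let $w\notin X$. The continuum $X$ joins $0$ to points far away. By Beurling's estimate, there is an absolute constant $M$ such that $X\cap\{1/M<|\cdot|<M\}$ has harmonic measure at least $\frac12$ from $w$. Its image lies in an annulus $\{1/M'<|\cdot|<M'\}$ and has the same harmonic measure from $\Psi(w)$. Beurling's estimate for the continuum $\Psi(X)$ now gives $1/M''\le|\Psi(w)|\le M''$. These constants do not depend on $z$ or on the radius. So \eqref{eq.liminf} is bounded outside a countable set, and $\Theta$ is quasiconformal.

Define a homeomorphism $\Theta_i$ between the spheres of the two matings by $h_i'h_i^{-1}$ and $\psi_i'\psi_i^{-1}$. It is conformal off $\hat h_i(\Lambda_G)$, and on that set it agrees with $Q_i'\Theta Q_i^{-1}$. By Rickman's lemma it is quasiconformal. The pair $(\Theta_0,\Theta_1)$ carries $\cC$ to $\cC'$, so its Beltrami coefficients satisfy the hypothesis of Proposition~\ref{prop.nolines}. Both maps are therefore M\"obius. By the normalization of $\psi_i$ and $\psi_i'$, they are the identity.
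\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $F_G$ be the limit mating with group $G$. It exists by Proposition~\ref{prop.limit} and (K4), and it is unique by Proposition~\ref{prop.unique}. Since $\Bb$ is compact, Proposition~\ref{prop.limit} shows that every point in the closure of $\B(f,g)$ has this form.

Suppose that one marked correspondence is a mating with both $G$ and $G'$. Then $(h_0')^{-1}h_0$ and $\phi_{G'}\phi_G^{-1}$ together form an orientation-preserving conjugacy on the sphere, conformal off $\Lambda_G$. By (K5) it agrees on $\Lambda_G$ with a quasiconformal conjugacy. So it is quasiconformal by Rickman's lemma, and M\"obius by (K5). Hence $G=G'$.

The limit set of $F_G$ is the preimage under a rational map of a homeomorphic copy of $\Lambda_G$. By (K1) it is locally connected. An $F_G$-invariant line field is invariant under $F_G^{-1}\circ F_G$ and $F_G\circ F_G^{-1}$, which contain the two covering correspondences. It therefore descends under both $R_0$ and $R_1$, and Proposition~\ref{prop.nolines} excludes it.

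Finally, let $G_n\to G$ in $\Bb$. By a diagonal argument, every limit of $F_{G_n}$ is $F_{G^*}$, with $G^*$ as in Proposition~\ref{prop.limit}. If $G\in\B$, every sequence converging to $G$ satisfies the condition in (K4). If $\Int K_G/G$ is empty or consists of thrice-punctured spheres, there are no nontrivial deformations supported in $\Int K_G$. In both cases $G^*=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $k=2d$, and let $f=g$ be the Blaschke product conjugate to $P$ on its bounded Fatou component. Let $\iota$ be the reflection in a diameter joining two vertices of $\Pi_0$, and put $t=\iota r_k$. The maps $t\gamma_j=\iota r_j$ pair the sides of $\Pi_0$. They generate the $(d+1)$-punctured sphere group $\widehat\Gamma$ of \cite{mm2}, which contains $\Gamma$ with index two. Its Bowen--Series map is $tE_0=E_1t^{-1}$. If $\chi$ conjugates this map to $f$, then $\chi_0=\chi$ and $\chi_1=\chi t$ satisfy \eqref{eq.chi}.

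Restriction to $\Gamma$ embeds the closed Bers slice of $\widehat\Gamma$ in $\Bb$. For a quasi-Fuchsian group in this slice, uniqueness gives $\psi_1=\psi_0$ and $h_1=h_0t$. So $\cC$ is symmetric, and $R_1=R_0\eta$ for a M\"obius involution $\eta$. The curve $\cC$ contains the graph of the conformal mating of \cite{mm2}. Thus $\eta\circ\Cov_0^{R_0}$ is the corresponding member of $\mathfrak B(P)$, and $F$ is its second iterate. By Proposition~\ref{prop.limit}, along a subsequence of any sequence both $R_0$ and $\eta$ converge without loss of degree. So our closure consists of the same correspondences as that of \cite{lmm1}.

In Section~\ref{sec.A} we may now take $Z_1=Z_0t$ and $Q_1=Q_0$. Then all of $\widehat\Gamma$ acts conformally on the domains $\hat h_0(W)$, and $G^*$ can be constructed $\widehat\Gamma$-equivariantly. Also, (K4) holds for the Bers slice of $\widehat\Gamma$. Hence the bijection of Theorem~\ref{B} restricts to a bijection from the closure of this slice onto the closure of $\mathfrak B(P)$. The theorem follows from Theorem~\ref{B} and the Ending Lamination Theorem \cite{bcm}.
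\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a boundary group of the four-punctured sphere, the quotient of $\Int K_G$ by $\widehat\Gamma$ is empty or consists of thrice-punctured spheres. So $G^*=G$ always holds, and the bijection is a homeomorphism. The classical Bers closure is a closed disk by Minsky's theorem \cite{minsky99}, which applies because four-punctured sphere groups and punctured torus groups are commensurable.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{abikoff} W.~Abikoff, On boundaries of Teichm\"uller spaces and on Kleinian groups, III, \emph{Acta Math.} 134 (1975).
\bibitem{bkr} Z.~Balogh, P.~Koskela, S.~Rogovin, Absolute continuity of quasiconformal mappings on curves, \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem{bers} L.~Bers, On boundaries of Teichm\"uller spaces and on Kleinian groups, I, \emph{Ann. of Math.} 91 (1970).
\bibitem{bowditch} B.~Bowditch, An upper bound for injectivity radii in convex cores, \emph{Groups Geom. Dyn.} 7 (2013).
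\bibitem{bcm} J.~Brock, R.~Canary, Y.~Minsky, The classification of Kleinian surface groups, II: The Ending Lamination Conjecture, \emph{Ann. of Math.} 176 (2012).
\bibitem{bh} S.~Bullett, P.~Ha\"issinsky, Pinching holomorphic correspondences, \emph{Conform. Geom. Dyn.} 11 (2007).
\bibitem{bl} S.~Bullett, L.~Lomonaco, Mating quadratic maps with the modular group II, \emph{Invent. Math.} 220 (2020).
\bibitem{bllm} S.~Bullett, L.~Lomonaco, M.~Lyubich, S.~Mukherjee, Mating parabolic rational maps with Hecke groups, preprint, 2024.
\bibitem{blr} S.~Bullett, L.~Lomonaco, M.~Ratis Laude, Matings between compositions of rational maps and free products of finite cyclic groups, arXiv:2607.14364.
\bibitem{bp} S.~Bullett, C.~Penrose, Mating quadratic maps with the modular group, \emph{Invent. Math.} 115 (1994).
\bibitem{dh} A.~Douady, J.~H.~Hubbard, On the dynamics of polynomial-like mappings, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 18 (1985).
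\bibitem{hk} J.~Heinonen, P.~Koskela, Definitions of quasiconformality, \emph{Invent. Math.} 120 (1995).
\bibitem{lmm1} Y.~Luo, M.~Mj, S.~Mukherjee, Teichm\"uller spaces, polynomial loci, and degeneration in spaces of algebraic correspondences, arXiv:2504.13107.
\bibitem{lmm2} Y.~Luo, M.~Mj, S.~Mukherjee, Combining cusped triangle groups with Blaschke products: commensurable matings, arXiv:2607.07886.
\bibitem{lmm3} Y.~Luo, M.~Mj, S.~Mukherjee, Mateability of Fuchsian lattices with polynomials, and failure of algebraicity, arXiv:2611.25006.
\bibitem{lmmn} M.~Lyubich, S.~Merenkov, S.~Mukherjee, D.~Ntalampekos, David extension of circle homeomorphisms, welding, mating, and removability, \emph{Mem. Amer. Math. Soc.} (2025); arXiv:2010.11256.
\bibitem{maskit} B.~Maskit, On boundaries of Teichm\"uller spaces and on Kleinian groups, II, \emph{Ann. of Math.} 91 (1970).
\bibitem{mcm} C.~McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, 1996.
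\bibitem{minsky99} Y.~Minsky, The classification of punctured-torus groups, \emph{Ann. of Math.} 149 (1999).
\bibitem{minsky} Y.~Minsky, The classification of Kleinian surface groups, I: Models and bounds, \emph{Ann. of Math.} 171 (2010).
\bibitem{mj1} M.~Mj, Cannon--Thurston maps for surface groups, \emph{Ann. of Math.} 179 (2014).
\bibitem{mj2} M.~Mj, Cannon--Thurston maps for Kleinian groups, \emph{Forum Math. Pi} 5 (2017).
\bibitem{mm1} M.~Mj, S.~Mukherjee, Combining rational maps and Kleinian groups via orbit equivalence, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{mm2} M.~Mj, S.~Mukherjee, Matings, holomorphic correspondences, and a Bers slice, \emph{J. \'Ec. polytech. Math.} 12 (2025).
\bibitem{ohshika} K.~Ohshika, Ending laminations and boundaries for deformation spaces of Kleinian groups, \emph{J. London Math. Soc.} 42 (1990).
\bibitem{rickman} S.~Rickman, Removability theorems for quasiconformal mappings, \emph{Ann. Acad. Sci. Fenn. Ser. A I} 449 (1969).
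\bibitem{sullivan} D.~Sullivan, On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions, in \emph{Riemann surfaces and related topics}, Ann. of Math. Studies 97, 1981.
\bibitem{tv} P.~Tukia, J.~V\"ais\"al\"a, Extension of embeddings close to isometries or similarities, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 9 (1984).
\end{thebibliography}

\end{document}
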